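\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Blowup or self-similarity for large mass radial solutions\\
of the parabolic-parabolic Keller--Segel model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the plane, the parabolic-parabolic Keller--Segel system has forward self-similar solutions of any mass $M>8\pi$, provided that the relaxation time $\tau$ of the chemoattractant is large. We classify the radial solutions in this regime, with no smallness condition on the data. For $\tau\ge\tau_0(M)$, a radial solution of mass $M$ either blows up in finite time or converges, at an algebraic rate, to one of exactly two self-similar solutions. The first one attracts an open set of data. The second one is a threshold: in its neighborhood, the data which it attracts separate blowup from convergence to the first one. Below its energy, the outcome is decided by the mass contained in an explicit disc.

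\medskip\noindent
{\bf Keywords} Keller--Segel model $\cdot$ self-similar solution $\cdot$ large time behavior $\cdot$ basin of attraction $\cdot$ threshold $\cdot$ blowup

\noindent
{\bf Mathematics Subject Classification} 35B40 $\cdot$ 35B44 $\cdot$ 35C06 $\cdot$ 35K40 $\cdot$ 92C17
\end{abstract}

\section{Introduction}\label{Sec:intro}

The Keller--Segel model describes cells which diffuse and climb the gradient of a chemical that they produce. In two dimensions the two effects have the same scaling, and the basic problem is to decide which of them wins. If the chemical adjusts instantaneously, the mass gives the answer: solutions spread in a self-similar way below $8\pi$ and blow up above it \cite{BDP}. The radial dynamics of that parabolic-elliptic model is now classified \cite{BC}. If the chemical has its own time scale, the mass no longer decides, and this paper is about what replaces it.

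\medskip
We study the parabolic-parabolic system
\begin{equation}\label{KS}
n_t=\Delta n-\nabla\cdot(n\nabla c)\,,\qquad \tau\,c_t=\Delta c+n\,,\qquad x\in\R^2,\ t>0\,,
\end{equation}
with $\tau>0$ and nonnegative data $(n_0,c_0)$. The mass $M=\int_{\R^2}n\rd x$ is conserved. Solutions are global if $M\le8\pi$ \cite{CC,Miz13,Hos}. For larger masses, radial solutions which blow up in finite time are known, for \eqref{KS} or for its variants with degradation of $c$ or in a disc. See \cite{HV,Sch} for constructions and \cite{MW,Miz20,MLL} for energy criteria.

A large mass does not force blowup, however. Biler, Corrias and Dolbeault \cite{BCD} proved that for every $M>8\pi$ and all large $\tau$ there are at least two positive \emph{forward self-similar solutions} of mass $M$,
\[
n(t,x)=t^{-1}\,n(1,x/\sqrt t)\,,\qquad c(t,x)=c(1,x/\sqrt t)\,,
\]
with $n(1,\cdot)$ and $c(1,\cdot)$ of class $C^2$ and vanishing at infinity. They asked whether these solutions attract other ones, what their basins of attraction are, and where the threshold between diffusion and aggregation lies.

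The available answers are perturbative or concern subcritical masses. Convergence to self-similarity is known for $\tau=1$ and small data \cite{N06}, and local stability for $M<8\pi$ and small $\tau$ \cite{CM,ACM}. The asymptotic result of \cite{CEM} concerns solutions which decay at the self-similar rate and whose mass is below a uniqueness threshold, which is at most $8\pi$. For large $\tau$, a contraction argument gives global solutions of large mass when $c_0$ is zero or small \cite{BGK,CEM}. It describes neither general data nor the neighborhood of the second self-similar solution.

There is a structural obstacle. For $\tau=0$, the equation in self-similar variables has a Lyapunov functional. The same holds for the semilinear heat equation, whose threshold solutions were studied in \cite{Kav,Kaw}. For $\tau>0$, the two rescaled equations are symmetric with respect to different weights, and no such functional seems to be known.

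\medskip
Let $\cX_M$ be the set of pairs $(n_0,c_0)$ of nonnegative radial Schwartz functions with $\int n_0\rd x=M$. We give it the topology of the norm $\|(1+|x|^2)n_0\|_{L^1}+\|n_0\|_{L^2}+\|c_0\|_{H^2}$. Our results can be summarized as follows.

\begin{theorem}\label{T:intro}
For every $M>8\pi$ there is $\tau_0(M)$ such that the following holds for $\tau\ge\tau_0(M)$. There are exactly two positive self-similar solutions of mass $M$, a diffuse one $(n_-,c_-)$ and a concentrated one $(n_+,c_+)$. Every solution with data in $\cX_M$ either blows up in finite time, or is global and satisfies, for one of the two signs and some $\gamma=\gamma(M,\tau)>0$,
\[
\|n(t)-n_\pm(t)\|_{L^1}+t\,\|n(t)-n_\pm(t)\|_{L^\infty}+\|c(t)-c_\pm(t)\|_{L^\infty}=O(t^{-\gamma})\quad\mbox{as }t\to\infty\,.
\]
The basin of attraction of $(n_-,c_-)$ is open. In a neighborhood of $(n_+(1),c_+(1))$, this basin and the set of blowup data are nonempty open sets, and they are separated by the set of data attracted by $(n_+,c_+)$.
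\end{theorem}

In particular, radial solutions can neither blow up in infinite time nor oscillate in self-similar variables. The theorem answers the questions of \cite{BCD} for radial data, in the regime of the main theorem of that paper. It does not cover nonradial data or moderate $\tau$, and the separation property is only proved locally.

The proof uses two functionals instead of one. Each self-similar solution defines a relative free energy, which decreases up to a quadratic remainder with no sign. States of bounded dissipation fall into two classes, according to whether the mass near the origin is close to $0$ or to $8\pi$. The main estimate, Proposition~\ref{P:key}, shows that the remainder is negligible in the class which contains the reference solution. An energy gap of order $\log\tau$ prevents any return from the first class to the second one.

Several tools are borrowed. Cumulated densities are used as in \cite{BCD}. Deducing blowup from an inequality between energy and dissipation is the method of \cite{W13,MW}. The logarithmic inequality of Lemma~\ref{L:lower} is a version of the one in \cite{MLL}, where the computation behind Lemma~\ref{L:entropy} can also be found. The criterion below the threshold energy follows the pattern of Payne and Sattinger \cite{PS}, and our energy barrier is inspired by the isoperimetric comparison of \cite{Suz}.

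Section~\ref{Sec:energy} introduces the relative free energy. Section~\ref{Sec:main} contains the cumulated densities formulation and the detailed statements. The estimates are established in Section~\ref{Sec:est} and the theorems are proved in Section~\ref{Sec:proofs}. Section~\ref{Sec:concl} discusses what remains open.

\section{Large mass self-similar solutions and a relative free energy}\label{Sec:energy}

Fix $M>8\pi$ and set $m=M/(2\pi)>4$ and $\eps=1/\tau$. Throughout, $\tau$ exceeds a number depending only on $M$, which is increased finitely many times. Constants $C$ depend only on $M$, while constants $C_\tau$ may also depend on $\tau$. The symbol $o(1)$ refers to $\tau\to\infty$.

We write radial solutions as
\[
n=\frac\tau{1+t}\,u(s,y)\,,\qquad c=v(s,y)\,,\qquad y=\frac{\tau\,|x|^2}{1+t}\,,\qquad s=\log(1+t)\,.
\]
With $'=\partial_y$, system \eqref{KS} becomes
\begin{equation}\label{resc}
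\eps\,u_s=4\,(y\,u\,\mu')'\,,\qquad v_s=4\,(y\,v')'+y\,v'+u\,,\qquad\mbox{where}\quad\mu:=\log u-v+\tfrac\eps4\,y\,.
\end{equation}
Unless otherwise indicated, integrals are taken in $y\in(0,\infty)$, and $\|\cdot\|$ is the norm of $L^2(0,\infty)$. Sobolev norms are those of the corresponding radial functions of $\xi\in\R^2$, $|\xi|^2=y$. A \emph{state} is a pair $(u,v)$ of Schwartz functions of $\xi$ with $u>0$, $v\ge0$ and $\int u=2m$.

We use three facts from \cite{NSY,BCD}.
\begin{itemize}
\item Every positive self-similar solution of mass $M$ is radial, with Gaussian decay. After a time shift by $1$, it is a stationary state $(U,V)$ of \eqref{resc}, which we call a \emph{profile}. For some $\sigma>0$,
\[
U=\sigma\,e^{V-\eps y/4}\,,\qquad 4\,(y\,V')'+y\,V'+U=0\,.
\]
\item The function $\Sigma:=-2yV'$ satisfies $0<\Sigma<4$ for $y>0$ \cite[Section~4.2]{BCD}.
\item There are at least two profiles if $8\pi<M<\frac{4\pi}e\,\frac{\tau-1}{\log\tau}$ \cite[Sections~2 and~3]{BCD}.
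\end{itemize}
Given a state and a profile, we always write
\[
f=u-U\,,\qquad w=v-V\,,\qquad g=4\,(y\,w')'+f\,.
\]

We also need two standard properties of the Cauchy problem. They follow from the contraction principle for Duhamel's formula in $(L^1\cap L^2)\times W^{1,4}$ and from parabolic smoothing.
\begin{itemize}
\item[(L1)] Data in $\cX_M$ have a unique maximal solution on an interval $[0,T)$. It stays in $\cX_M$, and $n$ has a Gaussian lower bound for $t>0$. If $T<\infty$, then $\|n(t)\|_{L^2}$ and $\|n(t)\|_{L^\infty}$ are unbounded. The time $T$ is lower semicontinuous in the data. For $t<T$, the pair $(n(t),c(t))$ depends continuously on the data in $\big(L^1((1+|x|^2)\rd x)\cap L^2\big)\times H^1$.
\item[(L2)] For each profile there is $r_\tau>0$ with the following property. If $r:=\|f\|_{L^1\cap L^2}+\|w\|_{H^2}\le r_\tau$ at time $s_0$, then the solution exists on $[s_0,s_0+2]$ and $\|f\|_{L^1}\le C_\tau r$ there. Moreover, $\|f\|_{L^\infty}+\|w\|_{L^\infty}\le C_\tau r$ on $[s_0+1,s_0+2]$.
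\end{itemize}

The \emph{relative free energy} and the \emph{dissipation} are defined by
\begin{gather*}
P=\int\Big(u\log\frac uU-f\,w+2\,y\,w'^2+\frac12\,w^2\Big)\,,\\
D=I+\|g\|^2+\|w\|^2\,,\qquad\mbox{where}\quad I=\frac1\eps\int y\,u\,\mu'^2\,.
\end{gather*}

\begin{lemma}\label{L:identity}
Along a solution we have $P_s=-\Pi$ for $s>0$, where
\begin{equation}\label{Pi}
\Pi:=4I+\|g\|^2-\int g\,w+\frac12\,\|w\|^2+R\ \ge\ \frac D6+3I+R\,,\qquad R:=\int y\,f\,w'\,.
\end{equation}
\end{lemma}

\begin{proof}
Since $\log(u/U)-w=\mu-\log\sigma$ and $\int u_s=0$, we have
\[
P_s=\int u_s\,\mu-\int(g-w)\,w_s=-4I-\int(g-w)(g+y\,w')\,.
\]
Now $\int y\,g\,w'=R$, because $\int y\,w'\,(y\,w')'=0$, and $\int y\,w\,w'=-\frac12\|w\|^2$. The inequality follows from $\frac56g^2-gw+\frac13w^2\ge0$.
\end{proof}

The whole difficulty is in the remainder $R$, which has no sign and no small factor.

\section{Cumulated densities and main results}\label{Sec:main}

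For a state $(u,v)$, let
\[
\phi(y)=\frac12\int_0^yu\,,\qquad S=-2\,y\,v'\,,\qquad Q=\phi-S=\frac12\int_0^y\big(4\,(z\,v')'+u\big)\rd z\,.
\]
Thus $2\pi\,\phi(s,y)$ is the mass in the disc $|x|^2\le y(1+t)/\tau$. For a profile, these functions are denoted by $\Phi$, $\Sigma$ and $Q_U$. The equation for $V$ gives
\begin{equation}\label{QU}
Q_U(y)=\frac14\int_0^y\Sigma\in[0,y]\,,\qquad\int\Sigma=4m\,.
\end{equation}
For the differences we write
\begin{equation}\label{Gamma}
N=\phi-\Phi\,,\qquad Z=S-\Sigma=-2\,y\,w'\,,\qquad\Gamma=N-Z=\frac12\int_0^yg\,,\qquad|\Gamma|\le\frac12\sqrt{yD}\,.
\end{equation}
Every state satisfies the local virial identity
\begin{equation}\label{virial}
2\,y\,u+\phi\,(\phi-4)=\int_0^y\Big(2\,z\,\mu'+Q-\frac\eps2\,z\Big)\,u\rd z\,.
\end{equation}
Indeed, both sides vanish at $0$, and they have the same derivative because $u'=u\,(\mu'-\frac S{2y}-\frac\eps4)$.

We identify data in $\cX_M$ with $(u(0),v(0))$, and denote by $\cB$ the set of data for which $T<\infty$.

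\begin{theorem}\label{T:class}
For $\tau\ge\tau_0(M)$ there are exactly two profiles $(U_\pm,V_\pm)$. They satisfy $\Phi_-(1)=o(1)$ and $\Phi_+(1)=4+o(1)$. There is $\gamma=\gamma(M,\tau)\in(0,1]$ such that $\cX_M$ is the disjoint union of $\cB$, $\cG_-$ and $\cG_+$, where $\cG_\pm$ is the set of data whose solution is global and satisfies
\begin{equation}\label{conv}
\|u(s)-U_\pm\|_{L^1\cap L^\infty}+\|v(s)-V_\pm\|_{L^\infty}=O(e^{-\gamma s})\quad\mbox{as }s\to\infty\,.
\end{equation}
The set $\cG_-$ is open.
\end{theorem}

We write $P_\pm$, $D_\pm$, $\Pi_\pm$ for the quantities relative to $(U_\pm,V_\pm)$, and set
\[
y_1=(\log\tau)^{-2}\,,\qquad m_1=\Phi_+(y_1)\,.
\]

\begin{theorem}\label{T:thr}
Let $\tau\ge\tau_0(M)$.
\begin{itemize}
\item[(i)] Consider data in $\cX_M$ with $\|\max\{v(0)-V_+,0\}\|_{H^1}\le1$ and $P_+(0)<0$. They belong to $\cB$ if $\phi(0,y_1)>m_1$, and to $\cG_-$ if $\phi(0,y_1)<m_1$.
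\item[(ii)] Both cases of (i) occur in every neighborhood of $(U_+,V_+)$.
\item[(iii)] There is an open neighborhood $\cO$ of $(U_+,V_+)$ in $\cX_M$ such that $\cB\cap\cO$ is open. Hence every continuous path in $\cO$ from $\cB$ to $\cG_-$ meets $\cG_+$.
\end{itemize}
\end{theorem}

Theorem~\ref{T:intro} follows from these two statements, since the time shift by $1$ only produces an error $O(1/t)$.

\begin{remark}
The names of the two solutions come from their shape for large $\tau$. By \eqref{prof} below, $U_\pm$ is close to a multiple of $e^{-\eps y/4}$ for $y\ge\sqrt\tau$, and has mass $o(1)$ in $1\le y\le\sqrt\tau$. If $\mathsf G$ is the heat kernel at time $1$, then $n_-(1)\rightharpoonup M\,\mathsf G$ and $n_+(1)\rightharpoonup8\pi\,\delta_0+(M-8\pi)\,\mathsf G$ as $\tau\to\infty$.
\end{remark}

\section{Qualitative properties of admissible states}\label{Sec:est}

All the estimates of this section hold at a fixed time. The evolution only enters through Lemma~\ref{L:adm}.

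\subsection{Preliminary estimates}

From $V(y)=\int_y^\infty\frac\Sigma{2z}\rd z$, $0<\Sigma<4$, \eqref{QU} and $2m\ge4\sigma/\eps$, every profile satisfies
\begin{equation}\label{prof}
V\le\frac{2m}y\,,\qquad V\le2m+2\log\frac1y\ \mbox{ for }y\le1\,,\qquad\|\Sigma\|+\|V\|\le C\,,\qquad\sigma\le C\eps\,.
\end{equation}
In particular,
\begin{equation}\label{prof2}
U\le C\eps\,e^{-\eps y/4}\quad\mbox{and}\quad|(yU)'|\le C\,(1+\eps y)\,U\qquad\mbox{for }y\ge1\,.
\end{equation}
Let $\omega(y)=\log(1+y^{-1/4})$. A state is called \emph{admissible} if $v\le A\,\omega$, where $A=A(M)$ is given by the next lemma.

\begin{lemma}\label{L:adm}
Let $(u,v)$ be a solution and $(U,V)$ a profile. Let $\chi$ solve $\chi_s=4(y\chi')'+y\chi'$ with $\chi(0)=\max\{v(0)-V,0\}$. Then $\|\chi(s)\|_{H^1}$ is nonincreasing and tends to $0$. There is $A=A(M)$ such that $V\le A\,\omega$, and $v(s)\le A\,\omega$ whenever $\|\chi(s)\|_{H^1}\le1$.
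\end{lemma}

\begin{proof}
In the original variables $\chi$ solves a heat equation. The rescaling preserves the Dirichlet norm and divides the $L^2$ norm by $\sqrt{1+t}$, up to a constant. This proves the first claim. Next, $V\le C\omega$ by \eqref{prof}, and $|\chi|\le C\|\chi\|_{H^1}\,\omega$ by the usual pointwise bounds for radial $H^1$ functions.

Averaging the heat kernel over circles gives $(e^{\theta\Delta}n)(x)\le C\,\theta^{-1}\min\{1,\sqrt\theta/|x|\}$ for radial $n\ge0$ of mass $M$. By Duhamel's formula for $w$ and $f\le u$,
\[
v-V-\chi\le C\int_0^{(1+t)/\tau}\min\Big\{1,\frac{\sqrt\theta}{|x|}\Big\}\frac{{\rm d}\theta}\theta\le C\log(1+y^{-1/2})\le C\,\omega\,.\qedhere
\]
\end{proof}

For admissible states we have $|w|\le C$ on $[1,\infty)$. It is convenient to use a dissipation which does not refer to a profile,
\[
D_0=I+\|4\,(y\,v')'+u\|^2+\|v\|^2\,.
\]
Since $4(yV')'+U=\Sigma/2$, the bounds \eqref{prof} give $|\sqrt D-\sqrt{D_0}|\le C$. We also have $|Q|\le\frac12\sqrt{yD_0}$.

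\begin{lemma}\label{L:large}
For every admissible state and every profile, $R\ge-I-C(1+\sqrt D)$.
\end{lemma}

\begin{proof}
Write $R=\int y\,u\,v'-\int y\,u\,V'-\int y\,U\,w'$. Since $v'=u'/u-\mu'+\eps/4$ and $\mu'\le\eps/4+\mu'^2/\eps$, the first term is at least $-2m-I$. The second one is nonnegative. In the third one, the part on $(0,1)$ is bounded by $m\sup_{(0,1)}|Z|\le C(1+\sqrt D)$. The rest equals $U(1)w(1)+\int_1^\infty(yU)'w$, which is bounded by \eqref{prof2}.
\end{proof}

By \eqref{Pi}, we can therefore fix $K=K(M)$ such that, for admissible states and any profile,
\begin{equation}\label{K}
D_0\ge K\ \Longrightarrow\ \Pi\ge\frac D{12}\,,\qquad\qquad D\le1\ \Longrightarrow\ D_0\le K\,.
\end{equation}
The admissible states with $D_0\le K$ are divided into the two classes
\[
\cC_-=\{D_0\le K,\ \phi(1)<2\}\,,\qquad\cC_+=\{D_0\le K,\ \phi(1)\ge2\}\,.
\]
Every profile belongs to one of them.

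We shall use two weighted inequalities. Let $\ell(y)=\log(2+\tau/y)$. For a function $h$, let $E(h)=\int y\,e^{-\eps y/4}h'^2$ and $\bar h=\frac\eps4\int h\,e^{-\eps y/4}$. Then
\begin{equation}\label{gauss}
\eps\int(1+\eps y)\,e^{-\eps y/4}(h-\bar h)^2\le C\,E(h)\,,\qquad(1+\eps y)\,e^{-\eps y/4}(h-\bar h)^2\le C\,\ell(y)\,E(h)\,.
\end{equation}
To see this, set $z=\eps y/4$ and $k=h-\bar h$, so that $E=\int z\,e^{-z}k_z^2\rd z$. The Gaussian Poincar\'e inequality gives $\int e^{-z}k^2\rd z\le E$. Integrating $(z\,e^{-z}k^2)_z=(1-z)\,e^{-z}k^2+2z\,e^{-z}k\,k_z$, we get $\int z\,e^{-z}k^2\rd z\le6E$, and then $\sup z\,e^{-z}k^2\le CE$. Finally, $|k(z)-k(1)|^2\le e\,E\log(1/z)$ for $z\le1$.

\begin{lemma}\label{L:quant}
Every state in $\cC_-\cup\cC_+$ satisfies
\begin{equation}\label{quant}
(1+\eps y)\,u\le C\eps\,\ell(y)\,e^v\,,\qquad\int_0^1y^{1/4}u\le\frac C{\log\tau}\,,\qquad\big|\phi(1)\,(\phi(1)-4)\big|\le\frac C{\log\tau}\,.
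\end{equation}
If in addition $\phi(y_0)\le1$ for some $y_0\in(0,1]$, then $v$ is bounded by a constant depending only on $M$ and $y_0$. In particular, $v\le C$ on $\cC_-$. Every profile satisfies $\int_1^\infty U\ge m-4$ and $\sigma\ge\eps/C$.
\end{lemma}

\begin{proof}
Let $h=\sqrt\tau\,e^{\mu/2}$, so that $u=\eps\,h^2e^{v-\eps y/4}$. Since $v\ge0$, we have $E(h)\le I/4$ and $\bar h^2\le m/2$. The first bound now follows from \eqref{gauss}. It shows that $u\le C\eps(\log\tau)^{A+1}$ on $[(\log\tau)^{-4},1]$, while the contribution of $y\le(\log\tau)^{-4}$ to $\int_0^1y^{1/4}u$ is at most $2m/\log\tau$. This gives the second bound. The third one follows from \eqref{virial} at $y=1$, since $\int_0^1y\,u\,|\mu'|\le\sqrt{2m\eps I}$ and $|Q|\le C\sqrt y$.

Assume $\phi(y_0)\le1$. On $(0,y_0]$ we have $S=\phi-Q\le1+C\sqrt y$. With constants depending on $y_0$, we obtain successively $e^v\le Cy^{-1/2}$, then $u\le Cy^{-3/4}$ by the first bound, then $S\le Cy^{1/4}$, and so $v\le C$.

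For a profile, $\Phi(1)\le4+o(1)$. Hence $m-4\le\int_1^\infty U\le C\sigma/\eps$.
\end{proof}

\subsection{Further estimates: the remainder}

\begin{proposition}\label{P:key}
Assume that a state and a profile both belong to $\cC_-$, or both belong to $\cC_+$. Then
\[
|R|\le\frac{C\,D}{\sqrt{\log\tau}}\,.
\]
Moreover, $\|f\|_{L^1(1,\infty)}+\|f\|_{L^2(1,\infty)}\le C\sqrt D$, and
\begin{equation}\label{by}
|N|\le C_\tau\sqrt D\,y^{-1/4}\,,\qquad|f|\le C_\tau\sqrt D\,(u+U)\,y^{-1/4}\qquad\mbox{on }(0,1]\,.
\end{equation}
\end{proposition}

\begin{proof}
Set
\[
q=\sigma^{-1/2}e^{\mu/2}\,,\qquad\nu=|N(1)|+\sqrt D\,,\qquad\beta=\eps\log\tau\,.
\]
Then $u=Ue^wq^2$ and $E(q)\le\frac\eps{4\sigma}I\le CD$.

\smallskip\noindent\emph{Step 1: the region $y\ge1$.} There we have $|w|\le C$, $Uq^2\le Cu$ and $(1+\eps y)(u+U)\le C\beta$. We integrate $f=Uq^2(e^w-1)+U(q+1)(q-1)$ on $(1,\infty)$, where $f$ has integral $-2N(1)$. By the Cauchy--Schwarz inequality, \eqref{prof2} and \eqref{gauss},
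\[
|\bar q-1|\int_1^\infty U(q+1)\le2\,|N(1)|+C\int_1^\infty u\,|w|+\int_1^\infty U(q+1)\,|q-\bar q|\le C\nu\,.
\]
Since $\int_1^\infty U\ge m-4$, this bounds $|\bar q-1|$, and \eqref{gauss} gives
\begin{equation}\label{q}
\int_1^\infty(1+\eps y)\,U\,(q-1)^2\le C\nu^2\,,\qquad|q-1|\le C\nu\sqrt{\ell(y)}\quad\mbox{on }(0,1]\,.
\end{equation}
The same expression for $f$ now shows that $\|f\|_{L^1(1,\infty)}+\|f\|_{L^2(1,\infty)}\le C\nu$. Hence $|N|\le C\nu$ on $[1,2]$. By \eqref{Gamma} the same holds for $w'$, and since $\|w\|\le\nu$ we get $|w(1)|\le C\nu$.

Let $H=q^2(e^w-1)-w$. Using $2qq'=q^2\mu'$, we find
\[
f\,w'=U\,H'-u\,\mu'\,(1-e^{-w})\,,\qquad|H|\le C\,q^2w^2+(q+1)\,|q-1|\,|w|\,.
\]
An integration by parts and \eqref{prof2} give
\[
\Big|\int_1^\infty y\,f\,w'\Big|\le U(1)\,|H(1)|+C\int_1^\infty(1+\eps y)\,U\,|H|+C\int_1^\infty y\,u\,|\mu'|\,|w|\,.
\]
The first term is at most $C\beta\sqrt{\log\tau}\,\nu^2$. The second one is at most $C\beta\|w\|^2+C\sqrt\beta\,\nu\,\|w\|$, by \eqref{q}. The third one is at most $C\sqrt I\,(\int_1^\infty\eps y\,u\,w^2)^{1/2}\le C\sqrt\beta\,D$. Thus
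\begin{equation}\label{outer}
\Big|\int_1^\infty y\,f\,w'\Big|\le C\sqrt\beta\,\nu^2\,.
\end{equation}

\smallskip\noindent\emph{Step 2: the region $y\le1$.} Here $u$ and $U$ may be very large, and we only use that they have bounded mass. The difference $\sqrt u-\sqrt U$ equals
\[
\sqrt u\,(1-e^{-w/2})+\sqrt U\,(q-1)\qquad\mbox{and also}\qquad\sqrt U\,e^{w/2}(q-1)+\sqrt U\,(e^{w/2}-1)\,.
\]
Using the first form if $w\ge0$ and the second one if $w<0$, we obtain
\begin{equation}\label{f}
|f|\le(u+U)\,\big(|w|+2\,|q-1|\big)\,.
\end{equation}
Let $Y=|w|+4|N|$. Since $w'=(\Gamma-N)/(2y)$ and $N'=f/2$, we have almost everywhere
\[
|Y'|\le\Big(\frac1{8y}+2\,(u+U)\Big)\,Y+\frac{\sqrt D}{\sqrt y}+4\,(u+U)\,|q-1|\,.
\]
We apply Gronwall's lemma backwards from $y=1$. As $\int(u+U)=4m$ and $Y(1)\le C\nu$, \eqref{q} gives $Y(y)\le C\nu\,y^{-1/8}\sqrt{\ell(y)}$. With \eqref{f}, it follows that
\begin{equation}\label{inner}
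|N|\le C\nu\sqrt{\log\tau}\;y^{-1/4}\,,\qquad|f|\le C\nu\sqrt{\log\tau}\;(u+U)\,y^{-1/4}\qquad\mbox{on }(0,1]\,.
\end{equation}
The second bound in \eqref{quant}, for the state and for the profile, then yields
\begin{equation}\label{moment}
\int_0^1\sqrt y\,|f|\le\frac{C\nu}{\sqrt{\log\tau}}\,.
\end{equation}

\smallskip\noindent\emph{Step 3: the mass of the core.} Subtracting the identities \eqref{virial} for the state and for the profile, we get
\[
2f(1)+\big(\phi(1)+\Phi(1)-4\big)\,N(1)=\int_0^1\Big(2\,y\,u\,\mu'+u\,\Gamma+f\,\big(Q_U-\tfrac\eps2\,y\big)\Big)\,.
\]
The three terms on the right are bounded by $C\sqrt{\eps D}$, by $C\sqrt D/\log\tau$, and by \eqref{moment}, respectively. Also $|f(1)|\le C\beta\sqrt{\log\tau}\,\nu$ by \eqref{inner}. Since the state and the profile are in the same class, \eqref{quant} gives $|\phi(1)+\Phi(1)-4|\ge3$. Therefore $|N(1)|\le C\nu/\sqrt{\log\tau}$, and in particular $\nu\le2\sqrt D$. This proves the bounds on $f$ and $N$ in the statement. By Minkowski's inequality and \eqref{moment}, we also have
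\[
|N(1)|+\|N\|_{L^2(0,1)}\le2\,|N(1)|+\frac12\int_0^1\sqrt y\,|f|\le\frac{C\sqrt D}{\sqrt{\log\tau}}\,.
\]

\smallskip\noindent\emph{Step 4: conclusion.} By \eqref{Gamma},
\[
\int_0^1y\,f\,w'=-\int_0^1N'\,(N-\Gamma)=-\frac12\,N(1)^2+N(1)\,\Gamma(1)-\frac12\int_0^1N\,g\,.
\]
By Step 3, this is bounded by $CD/\sqrt{\log\tau}$. It remains to add \eqref{outer}.
\end{proof}

\begin{corollary}\label{C:lyap}
Each class $\cC_\pm$ contains exactly one profile $(U_\pm,V_\pm)$, and
\begin{equation}\label{lyap}
\Pi_\pm\ge\frac{D_\pm}{12}\qquad\mbox{for all admissible states which are not in }\cC_\mp\,.
\end{equation}
\end{corollary}

\begin{proof}
For any profile in $\cC_\pm$, inequality \eqref{lyap} follows from \eqref{K}, \eqref{Pi} and Proposition~\ref{P:key}. A second profile in the same class is a stationary solution, so it has $\Pi=0$. Then $D=0$ and the two profiles coincide. Since there are at least two profiles, each class contains one.
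\end{proof}

\subsection{Bounds on the energy}

The next inequality is a radial form of the logarithmic Hardy--Littlewood--Sobolev inequality.

\begin{lemma}\label{L:entropy}
If $G\in C^1[0,1]$ satisfies $G'>0$, $G(0)=0$ and $G(1)=1$, then
\[
\int_0^1G'\log G'\rd z\ge\int_0^1\frac{(G-z)^2}{z(1-z)}\rd z\,.
\]
\end{lemma}

\begin{proof}
We integrate $G'\log G'\ge G'\log b+G'-b$ with $b=\frac{G(1-G)}{z(1-z)}$. A change of variable and an integration by parts give
\[
\int_0^1G'\log b\rd z=\int_0^1(1-G')\log\big(z(1-z)\big)\rd z=\int_0^1\frac{(G-z)(1-2z)}{z(1-z)}\rd z\,.
\]
On the other hand, $\int_0^1(G'-b)\rd z=\int_0^1(1-b)\rd z$, and $1-b=\frac{(G-z)^2-(G-z)(1-2z)}{z(1-z)}$.
\end{proof}

Take $G(z)=\phi(y_0z)/\phi(y_0)$ with $y_0\in(0,1]$. Since $\frac{(G-z)^2}{z(1-z)}\ge\frac{G^2}z-2$, every state satisfies
\begin{equation}\label{HLS}
\int_0^{y_0}u\log u\ge\frac4{\phi(y_0)}\int_0^{y_0}\frac{\phi^2}{2y}+2\,\phi(y_0)\log\frac1{y_0}-C\,.
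\end{equation}
An integration by parts also shows that
\begin{equation}\label{square}
2N(y_0)\,w(y_0)+\int_0^{y_0}\big(2\,y\,w'^2-f\,w\big)=\int_0^{y_0}\frac{Z^2-2NZ}{2y}\ge-\int_0^{y_0}\frac{N^2}{2y}\,.
\end{equation}

\begin{lemma}\label{L:lower}
Admissible states have the following properties.
\begin{itemize}
\item[(a)] $P_\pm\ge-C_\tau-C\log(2+D_\pm)$.
\item[(b)] If $\phi(1)=2$, then $P_-\ge4\log\tau-C$.
\item[(c)] If $\phi(y_0)\le m_0<4$ with $y_0\in(0,1]$, then $P_\pm\ge(1-\frac{m_0}4)\int u\log_+u-C_{\tau,y_0}$.
\end{itemize}
\end{lemma}

\begin{proof}
We use \eqref{square} with $y_0=1$, the inequality $N^2\le\phi^2+\Phi^2$, and $|w|\le C$ on $[1,\infty)$. For $y\ge1$ we have $U\le1$, hence $u\log(u/U)\ge u\log_+u-U$. This gives
\begin{equation}\label{lowerP}
P\ge\int_1^\infty u\log_+u+\int_0^1\Big(u\log u-\frac{\phi^2}{2y}\Big)-2\,\phi(1)\log\|U\|_{L^\infty}-\int_0^1\frac{\Phi^2}{2y}-C\,.
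\end{equation}
Statement (c) follows from this and \eqref{HLS}. For (b), use \eqref{HLS} with $y_0=1$ and the bound $U_-\le C\eps$, which holds by Lemma~\ref{L:quant}.

For (a), we claim that
\[
\int_0^1\Big(u\log u-\frac{\phi^2}{2y}\Big)\ge-C-C\int_0^1\frac{\max\{\phi-4,0\}}y\,.
\]
If $\phi(1)\le4$, this follows from \eqref{HLS} with $y_0=1$. Otherwise, take $y_0$ with $\phi(y_0)=4$. By \eqref{HLS}, the integral on $(0,y_0)$ is at least $8\log(1/y_0)-C$. On $(y_0,1)$ we use $u\log u\ge-1$ and $\phi^2\le16+(m+4)(\phi-4)$. The terms in $\log(1/y_0)$ cancel, which proves the claim.

Finally, \eqref{virial} gives $\phi\,(\phi-4)\le C\sqrt{y(1+D)}$ on $(0,1]$. Together with $\phi\le m$, this bounds the last integral by $C\log(2+D)$.
\end{proof}

\begin{lemma}\label{L:upper}
We have $P_-\le C$ on $\cC_-$. There is $d_\tau\in(0,1]$ such that every admissible state outside $\cC_\mp$ with $D_\pm\le d_\tau$ satisfies
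\[
|P_\pm|\le C_\tau D_\pm\,,\qquad\|u-U_\pm\|_{L^1\cap L^2}+\|v-V_\pm\|_{H^2}\le C_\tau\sqrt{D_\pm}\,.
\]
\end{lemma}

\begin{proof}
Let $\langle h\rangle=\frac1{2m}\int Uh$ and $\tilde u=Ue^w/\langle e^w\rangle$, which is proportional to $e^{v-\eps y/4}$. The Gaussian logarithmic Sobolev inequality \cite{Gro} and its stability under bounded perturbations \cite{HS} give $\int u\log(u/\tilde u)\le4e^{\sup v}I$. By Jensen's inequality, $\int u\log(\tilde u/U)\le\int f\,w$. Since $4\int y\,w'^2=\int(f-g)\,w$ and $\int u\log(u/U)\ge0$, we obtain
\begin{equation}\label{upperP}
-\int f\,w\le P\le4\,e^{\sup v}I+\frac12\int(f-g)\,w+\frac12\,\|w\|^2\,.
\end{equation}
On $\cC_-$, both $v$ and $V_-$ are bounded by $C$, so that $P_-\le C$.

A state as in the second claim belongs to $\cC_\pm$, by \eqref{K}. Fix $y_0\le1$ with $\Phi_\pm(y_0)\le\frac12$. By \eqref{by}, $\phi(y_0)\le1$ if $d_\tau$ is small. Lemma~\ref{L:quant} then gives $v\le C_\tau$ and $u\le C_\tau\,\ell(y)$. Hence Proposition~\ref{P:key} yields $\|f\|_{L^1\cap L^2}\le C_\tau\sqrt D$. The bound on $w$ follows from $\|w\|_{H^2}\le C(\|g\|+\|f\|+\|w\|)$, and the bound on $P$ from \eqref{upperP}.
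\end{proof}

\subsection{An energy barrier}

\begin{proposition}\label{P:barrier}
We have $m_1=4+o(1)$ and $m_1<4$. Every admissible state with $\phi(y_1)=m_1$ satisfies $P_+\ge0$.
\end{proposition}

\begin{proof}
We drop the index $+$. By \eqref{prof}, $U\le C\eps\,y^{-2}$ on $(0,1]$. Hence $m_1=\Phi(1)+o(1)=4+o(1)$. On $[y_1,1]$ we then have $\Sigma=\Phi-Q_U\ge2$, so that $V(y_1)\ge\log(1/y_1)$. Thus $b:=y_1^2\,U(y_1)$ satisfies $\eps y_1/C\le b\le C\eps\le y_1$. Since $\Sigma<4$, the function $y^2e^V$ is increasing, and $y^2U\le2b$ on $(0,y_1]$. Splitting the integral at $y=b$, we get
\[
\int_0^{y_1}y\,U\le2\,m\,b+2\,b\log\frac{y_1}b\le C\,b\log\tau\,.
\]
By \eqref{virial}, \eqref{QU} and the choice of $y_1$,
\[
m_1\,(4-m_1)\ge\frac{2b}{y_1}-C\,b\log\tau\ge\frac b{y_1}\ge\frac\eps C\,.
\]
Hence $m_1\le4-\eps y_1$. Using \eqref{virial} again, now with $Q_U\ge0$, we obtain
\begin{equation}\label{Bol}
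2\,y\,U\ge\Phi\,(4-\Phi-\eps y)\ge\Phi\,(m_1-\Phi)\qquad\mbox{on }(0,y_1]\,.
\end{equation}

Now let $N(y_1)=0$, and define $G$ by $\phi=m_1\,G(\Phi/m_1)$ on $[0,y_1]$. By \eqref{Bol} and Lemma~\ref{L:entropy},
\[
\int_0^{y_1}\frac{N^2}{2y}\le2m_1\int_0^1\frac{(G-z)^2}{z(1-z)}\rd z\le2m_1\int_0^1G'\log G'\rd z=\int_0^{y_1}u\log\frac uU\,.
\]
In view of \eqref{square}, the contribution of $(0,y_1)$ to $P$ is nonnegative.

On $(y_1,\infty)$ we have $\max\{U,Ue^w\}\le C\eps\,(1+y_1^{-1/4})^A\le1$. The inequality $u\log(u/U)-uw\ge u-Ue^w$ then gives
\[
u\log\frac uU-f\,w\ge f-U(e^w-1-w)\ge f-\frac12\,w^2\,.
\]
Since $\int_{y_1}^\infty f=0$, the contribution of $(y_1,\infty)$ is nonnegative as well.
\end{proof}

\section{Proofs}\label{Sec:proofs}

Let $s^*=\log(1+T)$. Both proofs rest on the following lemma.

\begin{lemma}\label{L:dyn}
Assume that a solution is admissible and stays outside $\cC_\mp$ on $[s_1,s^*)$, where $0<s_1<s^*$.
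\begin{itemize}
\item[(a)] If $s^*=\infty$, then $P_\pm\ge0$ on $[s_1,\infty)$, and \eqref{conv} holds.
\item[(b)] If $\phi(s,y_0)\le m_0<4$ on $[s_1,s^*)$ for some $y_0\in(0,1]$, then $s^*=\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop the index $\pm$. By \eqref{lyap}, $P_s\le-D/12$.

(a) Suppose that $P$ is not bounded below. Then Lemma~\ref{L:lower}(a) gives
\[
P_s\le-\frac1{24}\exp\Big(-\frac{P+C_\tau}C\Big)
\]
for large $s$, and $P$ reaches $-\infty$ in finite time, which is impossible. Hence $P$ is bounded below and $D$ is integrable in time. Along a sequence of times $D\to0$, so that $P\to0$ by Lemma~\ref{L:upper}. Thus $P$ decreases to $0$.

Once $P\le1$, we have $P\le C_\tau D$. This follows from Lemma~\ref{L:upper} if $D\le d_\tau$, and is obvious otherwise. Therefore $P=O(e^{-2\gamma s})$ for some $\gamma=\gamma(M,\tau)\in(0,1]$. Since $\int_{s-2}^{s-1}D\le12\,P(s-2)$, the interval $[s-2,s-1]$ contains a time at which $D=O(e^{-2\gamma s})$. Lemma~\ref{L:upper} and (L2), applied at that time, give \eqref{conv}.

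(b) Suppose that $T<\infty$. By Lemma~\ref{L:lower}(c), $\int u\log_+u$ is bounded and $D$ is integrable on $[s_1,s^*)$. In the original variables, $\int_{\R^2}n\log_+n\rd x$ is bounded and $\|c_t\|_{L^2}^2$ is integrable near $T$. From \eqref{KS},
\[
\frac12\,\frac{\rm d}{{\rm d}t}\,\|n\|_{L^2}^2+\|\nabla n\|_{L^2}^2=\frac12\int_{\R^2}n^3\rd x-\frac\tau2\int_{\R^2}n^2c_t\rd x\,.
\]
For $k>1$, the Gagliardo--Nirenberg inequalities give
\begin{gather*}
\int_{\R^2}n^3\rd x\le C\,\|\max\{n-k,0\}\|_{L^1}\,\|\nabla n\|_{L^2}^2+C\,k^2\,,\\
\int_{\R^2}n^2|c_t|\rd x\le C\,\|n\|_{L^2}\,\|\nabla n\|_{L^2}\,\|c_t\|_{L^2}\,.
\end{gather*}
By the entropy bound, $\|\max\{n-k,0\}\|_{L^1}$ is uniformly small for large $k$. The gradient terms can thus be absorbed, and Gronwall's lemma bounds $\|n\|_{L^2}$. This contradicts (L1).
\end{proof}

\subsection{Proof of Theorem \ref{T:class}}

The statements on the profiles are contained in Corollary~\ref{C:lyap} and Lemma~\ref{L:quant}. Let $\cW$ be the set of admissible states such that
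\[
\phi(1)<2\qquad\mbox{and}\qquad P_-<3\log\tau\,.
\]
It is disjoint from $\cC_+$, and it contains $\cC_-$ by Lemma~\ref{L:upper}.

Consider a solution which belongs to $\cW$ at a time $s_1>0$ and is admissible on $[s_1,s^*)$. As long as it stays in $\cW$, the energy $P_-$ is nonincreasing, by \eqref{lyap}. By Lemma~\ref{L:lower}(b), $\phi(s,1)$ cannot reach the value $2$. Hence the solution never leaves $\cW$. Lemma~\ref{L:dyn}, with $y_0=1$ and $m_0=2$, shows that its data belong to $\cG_-$.

Now take any data outside $\cB$. By Lemma~\ref{L:adm}, applied with $V=V_+$, there is $s_1>0$ such that $\|\chi(s_1)\|_{H^1}<1$. The solution is then admissible on $[s_1,\infty)$. If it meets $\cW$ in this interval, the data belong to $\cG_-$. Otherwise it never meets $\cC_-$ there, and the data belong to $\cG_+$ by Lemma~\ref{L:dyn}(a). This proves the trichotomy.

For data in $\cG_-$, the same argument provides a time $s>0$ at which
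\[
\|\chi(s)\|_{H^1}<1\,,\qquad\phi(s,1)<2\,,\qquad P_-(s)<3\log\tau\,.
\]
The functional $P_-$ is continuous in the topology of (L1), so these three inequalities persist for nearby data. Hence $\cG_-$ is open. \qed

\subsection{Proof of Theorem \ref{T:thr}}

(i) By Lemma~\ref{L:adm}, the solution is admissible on $(0,s^*)$. By continuity, $P_+<0$ and the inequality on $\phi(\cdot,y_1)$ still hold at some time $s_1>0$. Only these facts are used below.

Assume that $\phi(s_1,y_1)>m_1$. As long as this inequality persists, the solution is outside $\cC_-$, since $m_1>2$. Then $P_+$ is nonincreasing, and so stays negative. By Proposition~\ref{P:barrier}, the inequality persists on $[s_1,s^*)$. Lemma~\ref{L:dyn}(a) now excludes $s^*=\infty$.

Assume that $\phi(s_1,y_1)<m_1$. If the solution meets $\cC_-\subset\cW$, its data belong to $\cG_-$, as shown above. If it does not, then $P_+$ stays negative, and $\phi(s,y_1)<m_1<4$ on $[s_1,s^*)$ by Proposition~\ref{P:barrier}. Lemma~\ref{L:dyn} gives $s^*=\infty$ and then $P_+\ge0$, a contradiction.

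\smallskip
(ii) Let $\zeta$ be a smooth cutoff function of $\log y/\log y_1$, with values in $[0,1]$, equal to $1$ for $y\le y_1$ and to $0$ for $y\ge\sqrt{y_1}$. Then $\int y\,\zeta'^2=o(1)$ and $\|\zeta\|=o(1)$. Write $\langle h\rangle=\frac1{2m}\int U_+h$. Since both $m_1$ and $\Phi_+(1)$ equal $4+o(1)$,
\[
\int U_+\,(\zeta-\langle\zeta\rangle)^2=8\Big(1-\frac4m\Big)+o(1)\,.
\]
For small $|\lambda|$, consider the state $u=U_+e^{\lambda\zeta}/\langle e^{\lambda\zeta}\rangle$, $v=V_++\lambda\zeta$. It tends to $(U_+,V_+)$ in $\cX_M$ as $\lambda\to0$, and $\phi(y_1)-m_1$ has the sign of $\lambda$. Its energy is
\begin{align*}
P_+&=-2m\,\big(\log\langle e^{\lambda\zeta}\rangle-\lambda\langle\zeta\rangle\big)+\lambda^2\int\Big(2\,y\,\zeta'^2+\frac12\,\zeta^2\Big)\\
&=-\lambda^2\Big(4\Big(1-\frac4m\Big)+o(1)\Big)+O(|\lambda|^3)\,,
\end{align*}
which is negative for small $\lambda\ne0$.

\smallskip
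(iii) Let $r(s)=\|u-U_+\|_{L^1\cap L^2}+\|v-V_+\|_{H^2}$. By (L2), there is $r_1>0$ such that, if $r(s)\le r_1$, then the solution exists and satisfies $\phi(\cdot,1)>2$ on $[s,s+2]$. By Lemma~\ref{L:upper}, there is $d>0$ such that admissible states outside $\cC_-$ with $D_+\le d$ have $r\le r_1$. Let $\cO$ be the set of data with
\[
r(0)<r_1\,,\qquad\|v(0)-V_+\|_{H^1}<1\,,\qquad P_+(0)<d/12\,.
\]
The corresponding solutions are admissible on $(0,s^*)$.

Suppose that such a solution has $P_+\ge0$ on $(0,s^*)$. If $r(s)\le r_1$ and the solution has avoided $\cC_-$ up to time $s$, then it exists and avoids $\cC_-$ up to time $s+2$. Hence $\int_{s+1}^{s+2}D_+\le12\,P_+(0)<d$, and $r\le r_1$ at some time in $[s+1,s+2]$. By induction from $s=0$, the solution is global.

Consequently, for data in $\cB\cap\cO$ there is a time $s_1>0$ with $P_+(s_1)<0$. At that time $\phi(s_1,y_1)\ne m_1$ by Proposition~\ref{P:barrier}, and the proof of (i) forces $\phi(s_1,y_1)>m_1$. Both inequalities persist for nearby data, which therefore belong to $\cB$. Thus $\cB\cap\cO$ is open. Since $\cG_-$ is open too, the last assertion follows from the trichotomy and the connectedness of a path. \qed

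\section{Conclusions}\label{Sec:Conclusions}\label{Sec:concl}

For a fixed supercritical mass and a slowly diffusing chemoattractant, the two self-similar solutions of \cite{BCD} account for all global radial solutions. The diffuse one attracts an open set of data. The concentrated one takes over the role of the critical mass of the parabolic-elliptic model. It consists of an aggregate of mass close to $8\pi$ in unstable equilibrium with a Gaussian cloud. Below its energy, a slightly heavier aggregate collapses and a slightly lighter one dissolves.

Three questions are left open. First, we have not proved that $\cB$ is open in the whole of $\cX_M$, which would make the separation in Theorem~\ref{T:thr} global, nor that $\cG_+$ is a smooth hypersurface. Second, our argument needs $\tau$ to be large in terms of $M$. It does not reach $\tau=1$, or masses close to the largest mass of a self-similar solution. Third, the symmetry is used in an essential way in Proposition~\ref{P:key} and in the energy bounds. Without it, aggregates can move and, for $M\ge16\pi$, several of them can coexist, so that more than two classes of states have to be considered.

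\begin{thebibliography}{99}

\bibitem{ACM} F.~Alvarez Borges, K.~Carrapatoso, S.~Mischler, On the self-similar stability of the parabolic-parabolic Keller--Segel equation, arXiv:2311.00095.

\bibitem{BCD} P.~Biler, L.~Corrias, J.~Dolbeault, Large mass self-similar solutions of the parabolic-parabolic Keller--Segel model of chemotaxis, J. Math. Biol. 63 (2011); arXiv:0908.4493.

\bibitem{BGK} P.~Biler, I.~Guerra, G.~Karch, Large global-in-time solutions of the parabolic-parabolic Keller--Segel system on the plane, Commun. Pure Appl. Anal. 14 (2015); arXiv:1401.7650.

\bibitem{BDP} A.~Blanchet, J.~Dolbeault, B.~Perthame, Two-dimensional Keller--Segel model: optimal critical mass and qualitative properties of the solutions, Electron. J. Differential Equations 2006, no.~44.

\bibitem{BC} F.~Buseghin, C.~Collot, Classification of the dynamics of radial solutions to the 2D parabolic-elliptic Keller--Segel system, arXiv:2606.20870.

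\bibitem{CC} V.~Calvez, L.~Corrias, The parabolic-parabolic Keller--Segel model in $\R^2$, Commun. Math. Sci. 6 (2008).

\bibitem{CM} K.~Carrapatoso, S.~Mischler, Uniqueness and long time asymptotics for the parabolic-parabolic Keller--Segel equation, Comm. Partial Differential Equations 42 (2017); arXiv:1406.6006.

\bibitem{CEM} L.~Corrias, M.~Escobedo, J.~Matos, Existence, uniqueness and asymptotic behavior of the solutions to the fully parabolic Keller--Segel system in the plane, J. Differential Equations 257 (2014); arXiv:1403.2550.

\bibitem{Gro} L.~Gross, Logarithmic Sobolev inequalities, Amer. J. Math. 97 (1975).

\bibitem{HV} M.~A.~Herrero, J.~J.~L.~Vel\'azquez, A blow-up mechanism for a chemotaxis model, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 24 (1997).

\bibitem{HS} R.~Holley, D.~Stroock, Logarithmic Sobolev inequalities and stochastic Ising models, J. Statist. Phys. 46 (1987).

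\bibitem{Hos} T.~Hosono, Global existence for the fully parabolic Keller--Segel system with critical mass on the plane, arXiv:2602.03768.

\bibitem{Kav} O.~Kavian, Remarks on the large time behaviour of a nonlinear diffusion equation, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987).

\bibitem{Kaw} T.~Kawanago, Asymptotic behavior of solutions of a semilinear heat equation with subcritical nonlinearity, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996).

\bibitem{MLL} X.~Mao, M.~Liu, Y.~Li, Logarithmic energy--dissipation estimates for radial chemotaxis systems in critical dimensions, arXiv:2611.37285.

\bibitem{Miz13} N.~Mizoguchi, Global existence for the Cauchy problem of the parabolic-parabolic Keller--Segel system on the plane, Calc. Var. Partial Differential Equations 48 (2013).

\bibitem{Miz20} N.~Mizoguchi, Finite-time blowup in Cauchy problem of parabolic-parabolic chemotaxis system, J. Math. Pures Appl. 136 (2020).

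\bibitem{MW} N.~Mizoguchi, M.~Winkler, Blow-up in the two-dimensional parabolic Keller--Segel system, preprint.

\bibitem{N06} Y.~Naito, Asymptotically self-similar solutions for the parabolic system modelling chemotaxis, Banach Center Publ. 74 (2006).

\bibitem{NSY} Y.~Naito, T.~Suzuki, K.~Yoshida, Self-similar solutions to a parabolic system modeling chemotaxis, J. Differential Equations 184 (2002).

\bibitem{PS} L.~E.~Payne, D.~H.~Sattinger, Saddle points and instability of nonlinear hyperbolic equations, Israel J. Math. 22 (1975).

\bibitem{Sch} R.~Schweyer, Stable blow-up dynamic for the parabolic-parabolic Patlak--Keller--Segel model, arXiv:1403.4975.

\bibitem{Suz} T.~Suzuki, Global analysis for a two-dimensional elliptic eigenvalue problem with the exponential nonlinearity, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 9 (1992).

\bibitem{W13} M.~Winkler, Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system, J. Math. Pures Appl. 100 (2013); arXiv:1112.4156.

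\end{thebibliography}
\end{document}
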